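\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cR}{\mathcal R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\av}[1]{\langle #1\rangle_{\T}}

\begin{document}

\title[Even order periodic operators in the plane]{Even order periodic operators in the plane: the Bethe--Sommerfeld conjecture for variable leading coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study self-adjoint elliptic operators of order $2p\ge2$ in the plane with smooth periodic coefficients. The leading coefficients are allowed to vary. The results are as follows. (1) If the leading coefficients are close to constants and the lower order ones are arbitrary, then the spectrum has finitely many gaps and is purely absolutely continuous at high energy. This holds for all scalar operators, and for systems whose principal symbol has simple eigenvalues. (2) For a scalar operator with a strictly convex principal symbol no smallness is needed: one Diophantine invariant torus of the classical flow is enough. (3) If in (1) the lower order coefficients are also small, then there is no gap at all. In particular, smooth planar photonic and phononic crystals of small contrast have no gaps at any frequency.
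\end{abstract}

\maketitle

\section{Introduction and main results}

We study the self-adjoint operator $H$ in $L^2(\R^2,\C^N)$ defined by
\begin{equation}\label{H}
H=\sum_{|\alpha|\le m}q_\alpha(x)D^\alpha,\qquad D=-i\nabla,\qquad m=2p\ge2 .
\end{equation}
The $N\times N$ matrices $q_\alpha$ are smooth and periodic with respect to a lattice $\Gamma\subset\R^2$. The expression \eqref{H} is formally symmetric, and its principal symbol
\[
P(x,\xi)=\sum_{|\alpha|=m}q_\alpha(x)\xi^\alpha
\]
is positive definite for $\xi\ne0$. We write $\T=\R^2/\Gamma$ and $\Gamma^*=\{\theta:\theta\cdot\Gamma\subset2\pi\Z\}$.

Recall the basic facts of Floquet theory, see \cite{Ku}. Let $H(k)$, $k\in\R^2$, be the operator \eqref{H} on functions with $\phi(x+\gamma)=e^{ik\cdot\gamma}\phi(x)$, $\gamma\in\Gamma$. Its eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\dots$ are continuous in $k$. Their ranges are the spectral bands, and $\sigma(H)$ is the union of the bands. There is no singular continuous spectrum. A number is an eigenvalue of $H$ only if it belongs to $\sigma(H(k))$ for every $k$.

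After conjugation by the square root of the density $\varrho$, the following models have the form \eqref{H}:

(1) the operator $-\varrho^{-1}\nabla\cdot A\nabla$, which describes sound, both polarizations of light in a planar photonic crystal, and the Laplacian of a periodic metric;

(2) the fourth order operator of a thin plate with periodic stiffness and density;

(3) the Lam\'e system of a planar phononic crystal, where $N=2$.

On the real line, Badanin and Korotyaev \cite{BK} showed that the spectrum of an even order periodic operator is absolutely continuous and typically has infinitely many gaps. Bethe and Sommerfeld \cite{SB} predicted that in higher dimensions the number of gaps is finite. The known general proofs of their conjecture treat $H$ as a lower order perturbation of an operator with constant coefficients. In the models (1)--(3), however, the medium enters the leading coefficients, so the perturbation does not become weaker as the energy grows. Our aim is to prove the conjecture in this situation.

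We say that $H$ has the \emph{Bethe--Sommerfeld property} if there is $\lambda_0$ such that for every $\lambda\ge\lambda_0$

(a) the interval $[\lambda-\lambda^{-2},\lambda+\lambda^{-2}]$ lies in one spectral band;

(b) $\lambda\notin\sigma(H(k))$ for some $k$.

\noindent In this case $\sigma(H)\supset[\lambda_0,\infty)$, the number of gaps is finite, and the spectrum is purely absolutely continuous on $[\lambda_0,\infty)$.

The unperturbed operator is $H^0=P^0(D)$, where $P^0(\xi)=\sum_{|\alpha|=m}q^0_\alpha\xi^\alpha$ has constant coefficients. We assume that
\begin{equation}\label{simple}
P^0(\xi)\ \text{is Hermitian with simple positive eigenvalues for all}\ \xi\ne0 .
\end{equation}
For $N=1$ this is just ellipticity. We state our first result.

\begin{theorem}\label{T1}
Let $P^0$ satisfy \eqref{simple}. There are $r\in\mathbb N$ and $\varepsilon>0$, depending only on $P^0$ and $\Gamma$, such that every operator \eqref{H} with
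\[
\max_{|\alpha|=m}\|q_\alpha-q_\alpha^0\|_{C^r}<\varepsilon
\]
has the Bethe--Sommerfeld property.
\end{theorem}

{\bf Remark.} 1) The lower order coefficients may be arbitrarily large, and no convexity of the symbol is assumed.

2) The isotropic Lam\'e system satisfies \eqref{simple}, because its two wave speeds are different.

3) Absolute continuity can fail at low energy, even for a scalar operator with principal part $\Delta^2$. If the eigenvalues of $P^0$ are not simple, there can be infinitely many gaps. See the two examples in Section 5.

Next we drop the smallness assumption. A vector $\omega\in\R^2$ is called Diophantine if $|\omega\cdot\theta|\ge c|\theta|^{-\tau}$ for some $c,\tau>0$ and all $\theta\in\Gamma^*\setminus\{0\}$. A scalar symbol $P$ \emph{has a Diophantine torus} if there is a smooth real function $u$ with periodic gradient such that
\[
P(x,\nabla u(x))=1,
\]
and some diffeomorphism of the form $x\mapsto x+(\text{periodic})$ takes the vector field $\partial_\xi P(x,\nabla u(x))$ to a constant Diophantine vector. The graph of $\nabla u$ is then an invariant torus of the Hamiltonian flow of $P$.

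\begin{theorem}\label{T2}
Let $N=1$ and let the Hessian $\partial_\xi^2P(x,\xi)$ be positive definite for $\xi\ne0$. Suppose that $P$ has a Diophantine torus. Then

i) every operator \eqref{H} with principal symbol $P$ has the Bethe--Sommerfeld property;

ii) for some $r$, the same holds for all operators whose leading coefficients are sufficiently close in $C^r$ to those of $P$.
\end{theorem}

{\bf Remark.} 1) For a Riemannian metric the assumption says that $\T$ has one foliation by geodesics which is smoothly conjugate to a linear foliation of Diophantine slope. The other geodesics may be chaotic.

2) Let $\Gamma=\Z^2$ and $P=|\xi|^2/(f(x_1)+g(x_2))$ with $f,g>0$. Put $\nabla u=(\sqrt{f+c},\sqrt{g-c})$. The corresponding flow separates after a time change, and its rotation number is strictly monotone in the small parameter $c$. So $P$ has Diophantine tori. Thus Theorem \ref{T2} covers a neighborhood of every smooth separable medium, however large its contrast.

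When the whole perturbation is small, all gaps disappear.

\begin{corollary}\label{C}
Let $P^0$ satisfy \eqref{simple}. There are $r$ and $\varepsilon>0$ such that, if all coefficients of $H-H^0$ have $C^r$ norm less than $\varepsilon$, then $\sigma(H)$ is a half-line.
\end{corollary}

We turn to earlier work. For $-\Delta+V$ the conjecture was proved in the plane by Skriganov \cite{Sk1} and by Dahlberg and Trubowitz \cite{DT}, in dimension three by Skriganov \cite{Sk2}, in dimension four by Helffer and Mohamed \cite{HM}, and in all dimensions by Parnovski \cite{P}; see also Veliev \cite{Ve}. Magnetic operators in the plane were treated by Mohamed \cite{Mh} and Karpeshina \cite{Ka2}. For polyharmonic operators see \cite{Ka1}, \cite{PS1}, \cite{BP}. Parnovski and Sobolev \cite{PS2} allowed any perturbation of $(-\Delta)^p$ of order less than $2p$. Dirac systems were considered in \cite{LMPPS}. In all these papers the principal part is constant.

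Much less is known for variable leading coefficients. Gaps can be opened in high contrast media \cite{FK}, and a periodic metric in the plane can have arbitrarily many of them \cite{G}. The closest result that we know is due to Vorobets \cite{Vo}. It gives finitely many gaps for a photonic crystal with separable permittivity $f(x_1)+g(x_2)$, and no gaps if such a medium is nearly homogeneous. Its proof separates the variables. To our knowledge, the conjecture has not been established before on any open set of leading coefficients.

For scalar second order operators in the plane, absolute continuity is known at all energies \cite{Mo}, \cite{SS}; see \cite{FH} for generic leading coefficients in any dimension. So (b) is of interest mainly for higher order operators and for systems.

Several ingredients of our proof are classical. Quasimodes on invariant tori go back to Lazutkin \cite{L} and Colin de Verdi\`ere \cite{CdV}, and such tori were used to study band functions by Asch and Knauf \cite{AK}. Our normal form is a version of the gauge transform \cite{So}, \cite{PS2}. As in \cite{Ka1}, \cite{Ve}, \cite{P}, we look for a simple eigenvalue of $H(k)$ that crosses the level $\lambda$.

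The difficulty is to isolate this eigenvalue from the others, for which no asymptotics is available. We use invariant tori with parallel frequencies, which cut the energy surface into pieces. In each piece the velocity transversal to the common frequency has a fixed sign. Therefore the unknown eigenvalues are monotone along the curve on which our eigenvalue equals $\lambda$, and they can be avoided. In dimension three and higher, invariant tori do not separate the energy surface, and the argument does not apply.

The paper is arranged as follows. Section 2 deals with the unperturbed operator. In Section 3 we introduce model operators and construct their approximate Bloch solutions. In Section 4 we prove that the bands of model operators overlap. In Section 5 we reduce $H$ to model operators, prove the main results and give two examples. Two technical lemmas are proved in the Appendix.

\section{Properties of the unperturbed operator}

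Let $P^0_1<\dots<P^0_N$ be the eigenvalues of $P^0$. They are even, homogeneous of degree $m$, and real analytic for $\xi\ne0$. The sets $S_a=\{P_a^0=1\}$ are disjoint closed analytic curves, symmetric about the origin.

\begin{lemma}\label{L0}
i) If $(S_a+v)\cap S_b$ is infinite, then $v=0$ and $a=b$.

ii) After a rotation of the plane, the vector $(1,0)$ is Diophantine and the following holds. There are only finitely many points $\xi^1,\dots,\xi^J$ on the curves $S_a$ at which $\partial_{\xi_2}P^0_a=0$. The numbers
\[
\kappa_j^0=\frac{\partial_{\xi_2}^2P_a^0(\xi^j)}{\partial_{\xi_1}P_a^0(\xi^j)},\qquad \xi^j\in S_a,
\]
are non-zero, and $\kappa^0_j\ne\kappa^0_1$ for $j\ge2$.

iii) Every $\lambda>0$ is an interior point of a band of $H^0$.
\end{lemma}

\begin{proof}
i) Two compact connected analytic curves with infinitely many common points coincide. Then $S_b$ has the centers of symmetry $0$ and $v$. Hence $v=0$, and so $a=b$.

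ii) The curvature of each $S_a$ has finitely many zeros. Let $e(t)=(\cos t,\sin t)$, and take an interval of angles $t$ for which $e(t)$ is not normal to any $S_a$ at such a zero. On this interval the points at which $e(t)$ is normal are analytic functions $\xi^1(t),\dots,\xi^J(t)$. They satisfy
\[
\frac{d\xi^j}{dt}=\frac{e'(t)}{\kappa_j^0(t)},
\]
where $\kappa^0_j(t)\neq0$ is computed in the frame $e(t),e'(t)$. If $\kappa_j^0\equiv\kappa_1^0$ for some $j\ge2$, then $\xi^j-\xi^1$ is constant, contrary to i). So the equalities $\kappa_j^0(t)=\kappa_1^0(t)$ hold only on a discrete set. It remains to recall that almost every direction is Diophantine.

iii) The eigenvalues of $H^0(k)$ are $P_a^0(k+\theta)$, $\theta\in\Gamma^*$. By i), for all but finitely many points $k$ of the curve $P_1^0(k)=\lambda$ the eigenvalue $\lambda$ is simple. Its gradient at such a point does not vanish.
\end{proof}

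\section{Approximate Bloch solutions}

Let $S^s$ be the class of smooth symbols $a(x,\xi)$, periodic in $x$, with $|\partial_x^\alpha\partial_\xi^\beta a|\le C_{\alpha\beta}\jb\xi^{s-|\beta|}$, where $\jb\xi=(1+|\xi|^2)^{1/2}$. A symbol is classical if it has an asymptotic expansion in homogeneous terms of degrees $s,s-1,\dots$. We write $a^w$ for the Weyl quantization and $\av a$ for the mean in $x$.

For functions with quasimomentum $k$ we use the scalar product $(\phi,\psi)=\av{\phi\bar\psi}$ and the orthonormal basis $e_\xi=e^{i\xi\cdot x}$, $\xi\in k+\Gamma^*$. Put $\phi_\xi=(\phi,e_\xi)$ and $\|\phi\|_s=\|\jb D^s\phi\|$. The matrix of $a^w$ in this basis is
\begin{equation}\label{mat}
(a^w)_{\xi\xi'}=\hat a\Bigl(\xi-\xi',\frac{\xi+\xi'}2\Bigr),\qquad \hat a(\theta,\xi)=\av{e^{-i\theta\cdot x}a(x,\xi)} .
\end{equation}
Suppose that $a$ and all its $x$-derivatives are $O(\jb\xi^s)$. Then for every $L$
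\begin{equation}\label{decay}
|(a^w)_{\xi\xi'}|\le C_L\jb{\xi-\xi'}^{-L}\jb\xi^s .
\end{equation}
By the Schur test, any matrix $A$ with this bound satisfies
\begin{equation}\label{schur}
\|A\phi\|\le C\|\phi\|_s,\qquad |(A\phi,\phi)|\le C\|\phi\|_{s/2}^2 .
\end{equation}

Assume from now on that $(1,0)$ is Diophantine, that is,
\begin{equation}\label{dio}
|\theta_1|\ge c|\theta|^{-\tau},\qquad \theta\in\Gamma^*\setminus\{0\}.
\end{equation}
A \emph{model operator} is a scalar operator $H=h^w$, where $h\in S^m$ is real and classical, and its principal part $P$ is positive for $\xi\ne0$ and has the following property. There are finitely many points $\xi^j$ such that, for all $x$,
\begin{equation}\label{model}
\begin{gathered}
P(x,\xi^j)=1,\qquad \partial_{\xi_2}^2P(x,\xi^j)\ne0,\\
\partial_{\xi_2}P(x,\xi)=0\quad\Longleftrightarrow\quad \xi\in\cR:=\bigcup_j\{t\xi^j:t\ge0\}.
\end{gathered}
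\end{equation}
By Euler's identity, $\xi_1^j\ne0$, and $\partial_{\xi_1}P(x,\xi^j)$ does not depend on $x$. Put
\begin{equation}\label{vk}
v_j=\partial_{\xi_1}P(x,\xi^j)=\frac m{\xi_1^j},\qquad \kappa_j=\frac{\av{\partial_{\xi_2}^2P(\cdot,\xi^j)}}{v_j}.
\end{equation}

In this section and the next, $\lambda$ is large, and
\[
\rho=\lambda^{1/m},\qquad R=\rho^{1/(10+\tau)} .
\]
Constants do not depend on $\lambda$ or $k$. By elliptic regularity, a normalized eigenfunction $\phi$ of $H(k)$ with eigenvalue at most $2\lambda$ satisfies
\begin{equation}\label{reg}
\|\phi\|_s\le C_s\rho^s,\qquad s\ge0 .
\end{equation}
The derivative of the matrix \eqref{mat} in $k$ is the matrix of $(\partial_\xi a)^w$. So \eqref{schur}, \eqref{reg} and the Hellmann--Feynman formula show that, for some constant $C$,
\begin{equation}\label{lip}
(\lambda_n(k)+C)^{1/m}\ \text{is Lipschitz in }k,\ \text{uniformly in }n.
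\end{equation}

We first describe $H$ near the points $\rho\xi^j$.

\begin{lemma}\label{L1}
Let $H$ be a model operator and fix $M>0$. There are real polynomials
\[
K_j(\eta)=v_j\eta_1+\sigma_j+\sum_{l=1}^\nu\rho^{-l}K_{jl}(\eta),\qquad \deg K_{jl}\le l+1,\qquad \partial_{\eta_2}^2K_{j1}=v_j\kappa_j,
\]
where $\nu,\sigma_j,K_{jl}$ do not depend on $\rho$, with the following properties. For $|\xi-\rho\xi^j|\le3R$ put
\[
E(\xi)=\lambda+\rho^{m-1}K_j(\xi-\rho\xi^j).
\]
For each such $\xi$ there is a function $\psi_\xi$ with quasimomentum $\xi$ such that

i) $\|(H-E(\xi))\psi_\xi\|\le\rho^{-M}$, and $\psi_\xi$ satisfies \eqref{reg};

ii) $|(\psi_\xi,\psi_{\xi'})-\delta_{\xi\xi'}|\le\rho^{-M}$ whenever $\xi-\xi'\in\Gamma^*$;

iii) if $|\xi-\rho\xi^j|\le R$, then $\|e_\xi-\sum c_{\xi'}\psi_{\xi'}\|\le\rho^{-M}$ for some numbers with $\sum|c_{\xi'}|\le C$. The sums run over $\xi'\in\xi+\Gamma^*$ with $|\xi'-\xi|\le R$.
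\end{lemma}

\begin{proof}
Fix $j$ and put $\epsilon=1/\rho$. Taylor's formula and \eqref{model} give, for every $\nu$,
\begin{equation}\label{taylor}
\rho^{1-m}\bigl(h(x,\rho\xi^j+\eta)-\lambda\bigr)=\sum_{l=0}^\nu\epsilon^lb_l(x,\eta)+O\bigl(\epsilon^{\nu+1}\jb\eta^{\nu+m+2}\bigr),
\end{equation}
together with all $x$-derivatives. For $|\eta|\ge c\rho$ this holds because every term is bounded by the remainder. Here $b_l$ is a real polynomial in $\eta$ of degree at most $l+1$. We have $b_0=v_j\eta_1+\sigma(x)$, and the quadratic part of $b_1$ is $\frac12\partial_\xi^2P(x,\xi^j)\eta\cdot\eta$.

Consider the formal series $B=\sum_{l\ge0}\epsilon^lb_l^w$ of symmetric differential operators. By \eqref{dio}, the equation $\partial_{x_1}g=f$ has a smooth periodic solution for every smooth periodic $f$ with zero mean. Choose a real $g_0(x)$ with $v_j\partial_{x_1}g_0=\av\sigma-\sigma$, and replace $B$ by $e^{-ig_0}Be^{ig_0}$. This turns $b_0$ into $v_j\eta_1+\sigma_j$, where $\sigma_j=\av\sigma$. It preserves the degree bounds and the quadratic part of $b_1$.

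Suppose that the terms of index less than $l$ do not depend on $x$, and denote the current term of index $l$ again by $b_l$. Solve
\[
v_j\partial_{x_1}g_l=\av{b_l}-b_l
\]
for a real polynomial $g_l$ in $\eta$ of degree at most $l+1$. Replace $B$ by $e^{-i\epsilon^lg_l^w}Be^{i\epsilon^lg_l^w}$. Since $i[D_1,g_l^w]=(\partial_{x_1}g_l)^w$, the term of index $l$ becomes $K_{jl}:=\av{b_l}$. The degree bounds persist, because the commutator of operators of orders $l+1$ and $l'+1$ has order at most $l+l'+1$.

The product of these exponentials is a formal series $U=\sum\epsilon^lU_l$ of periodic differential operators, and $U_l$ has order at most $2l$. With $B$ the original series, we have
\[
U^*U=UU^*=1,\qquad BU=UK_j(D).
\]
Now truncate $B$, $U$ and $K_j$ at $l=\nu$. The three identities then hold up to $\epsilon^{\nu+1}$ times differential operators of order at most $4\nu+1$ with bounded coefficients. Put
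\[
\psi_\xi=e^{i\rho\xi^j\cdot x}Ue_\eta,\qquad \eta=\xi-\rho\xi^j .
\]
For $|\eta|\le3R$, these errors and the remainder in \eqref{taylor} contribute at most $C\rho^{m-1}\epsilon^{\nu+1}R^{4\nu+m+2}$. Since $R^{10}\le\rho$, this is $O(\rho^{-M-1})$ for large $\nu$. This proves the first estimate in i), and ii) for points near the same $\rho\xi^j$.

Since $\epsilon R^2\le1$, we have for $|\eta|\le 3R$ and every $L$
\[
|(Ue_\eta,e_{\eta'})|+|(U^*e_\eta,e_{\eta'})|\le C_L\jb{\eta-\eta'}^{-L},\qquad \eta'\in\eta+\Gamma^*.
\]
This gives \eqref{reg} for $\psi_\xi$. It also gives ii) for points near different $\rho\xi^j$, as these are at distance at least $c\rho$. For iii), write $e_\eta=U(U^*e_\eta)+O(\rho^{-M-1})$ and expand $U^*e_\eta$ in the basis $e_{\eta'}$. The terms with $|\eta'-\eta|>R$ contribute $O(\rho^{-\infty})$, because $\|Ue_{\eta'}\|\le C\jb{\eta'}^{2\nu}$.
\end{proof}

The next lemma shows that an approximate eigenfunction which is small near the points $\rho\xi^j$ is small along the whole set $\cR$.

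\begin{lemma}\label{L2}
There is $c_0>0$ such that the following holds with $R_0=c_0R$. Let $|E-\lambda|\le1$ and $\|\phi\|\le2$. Suppose that $\|(H(k)-E)\phi\|\le\beta$, and that $|\phi_\xi|\le\beta$ whenever $|\xi-\rho\xi^j|\le R$ for some $j$. Then for every $L$
\[
|\phi_\xi|\le C\beta+C_L\rho^{-L}\qquad\text{if}\quad\dist(\xi,\cR)\le2R_0 .
\]
\end{lemma}

\begin{proof}
Put $\bar P(\xi)=\av{P(\cdot,\xi)}$. Let $\dist(\xi,\cR)\le4R_0$, and let $|\xi-\rho\xi^j|>R$ for all $j$. The function $\bar P^{1/m}$ is Lipschitz and equals $t$ at $t\xi^j$. So for small $c_0$ we have $|\bar P(\xi)^{1/m}-\rho|\ge cR$, and hence
\[
|\bar P(\xi)-E|\ge cR(\rho+|\xi|)^{m-1}.
\]
By \eqref{model} and \eqref{vk}, $P-\bar P$ vanishes to second order on $\cR$. Therefore, together with all $x$-derivatives,
\[
h(x,\xi)-\bar P(\xi)=O\bigl(\jb\xi^{m-1}+R^2|\xi|^{m-2}\bigr)=O\bigl((\rho+|\xi|)^{m-1}\bigr).
\]
Replacing the midpoint in \eqref{mat} by $\xi$ changes the entry by $O(\jb{\xi-\xi'}^{-L}\jb\xi^{m-1})$. Thus
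\[
|H_{\xi\xi'}-\bar P(\xi)\delta_{\xi\xi'}|\le C_L\jb{\xi-\xi'}^{-L}(\rho+|\xi|)^{m-1},
\]
and the row of $(H(k)-E)\phi$ with index $\xi$ gives
\[
|\phi_\xi|\le C\beta+\frac{C_L}R\sum_{\xi'}\jb{\xi-\xi'}^{-L}|\phi_{\xi'}| .
\]
By assumption this inequality also holds near the points $\rho\xi^j$.

Let $A(t)=\sup\{|\phi_\xi|:\dist(\xi,\cR)\le t\}$, so that $A(t)\le2$. Fix an integer $l$ and put $t_0=2R_0/l$. Splitting the sum at $|\xi-\xi'|=t_0$, we get
\[
A(t)\le C\beta+CR^{-1}A(t+t_0)+O(\rho^{-\infty}),\qquad t\le4R_0 .
\]
After $l$ iterations, $A(2R_0)\le C\beta+O(R^{-l})$. Since $l$ is arbitrary, the lemma follows.
\end{proof}

\section{Properties of the band functions}

Let $H$ be a model operator. Put $\mu(\xi)=\av{\partial_{\xi_2}P(\cdot,\xi)}$. By \eqref{model}, the sign of $\partial_{\xi_2}P$ does not depend on $x$, and its zeros on the unit circle are simple. Hence
\begin{equation}\label{mu}
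\partial_{\xi_2}P=\mu(\xi)\,b(x,\xi),\qquad |\mu(\xi)|\ge c\dist(\xi,\cR)\,|\xi|^{m-2},
\end{equation}
where $b\ge c>0$ is smooth for $\xi\ne0$ and homogeneous of degree zero.

Consider a curve
\begin{equation}\label{curve}
k(s)=k_0+(\chi(s),s),\qquad 0\le s\le1,\qquad |\chi'(s)|\le C/\rho .
\end{equation}
Let $\Theta_\pm$ be the set of those $\theta\in\Gamma^*$ for which $\xi=k(0)+\theta$ satisfies
\[
\pm\mu(\xi)>0,\qquad \dist(\xi,\cR)\ge R_0,\qquad |\xi|\le\rho R^{1/2}.
\]
Let $\Pi_\pm$ be the projection onto the span of $e_{k(s)+\theta}$, $\theta\in\Theta_\pm$. We regard
\[
H_\pm(s)=\Pi_\pm H(k(s))\Pi_\pm
\]
as Hermitian matrices indexed by the fixed sets $\Theta_\pm$. Their size is at most $C\rho^2R$.

\begin{lemma}\label{L3}
i) For large $\rho$ we have $\pm\frac d{ds}H_\pm(s)\ge1$.

ii) For every $\delta>0$, the set of $s$ with $\dist(\lambda,\sigma(H_\pm(s)))\le\delta$ has measure at most $C\rho^2R\delta$.
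\end{lemma}

\begin{proof}
i) We treat $H_+$; the other case is the same. The derivative is the compression of $(\partial_{\xi_2}h+\chi'\partial_{\xi_1}h)^w$. Since $|k(s)-k(0)|\le2$, all points $\xi,\xi'$ that occur satisfy
\[
\mu(\xi)\ge cR\jb\xi^{m-2},\qquad cR\le|\xi|\le2\rho R^{1/2}.
\]
Put $w=|\mu|^{1/2}$, and modify $b$ near $\xi=0$ to a positive symbol in $S^0$. The product $w(\xi)w(\xi')$ lies between $\mu(\xi)$ and $\mu(\xi')$. Therefore
\[
\Bigl|\mu\Bigl(\frac{\xi+\xi'}2\Bigr)-w(\xi)w(\xi')\Bigr|\le C|\xi-\xi'|\,(|\xi|+|\xi'|)^{m-2}.
\]
Moreover, $\partial_{\xi_2}h-\mu b=O(\jb\xi^{m-2})$ with all $x$-derivatives. So the compressions of $(\partial_{\xi_2}h)^w$ and of $w(D)b^ww(D)$ differ by a matrix that satisfies \eqref{decay} with exponent $m-2$.

Let $\phi=\Pi_+\phi$. G\aa rding's inequality $(b^wf,f)\ge c\|f\|^2-C\|f\|_{-1/2}^2$ applies to $f=w(D)\phi$. Its last term can be absorbed, because $f$ has only frequencies $|\xi|\ge cR$. Using \eqref{schur}, we obtain
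\[
((\partial_{\xi_2}h)^w\phi,\phi)\ge c\|w(D)\phi\|^2-C\|\phi\|^2_{(m-2)/2}\ge(c'R-C)\|\phi\|^2_{(m-2)/2}.
\]
On the other hand,
\[
|\chi'|\,|((\partial_{\xi_1}h)^w\phi,\phi)|\le C\rho^{-1}\|\phi\|^2_{(m-1)/2}\le CR^{1/2}\|\phi\|^2_{(m-2)/2}.
\]
As $m\ge2$, this proves i).

ii) By i) and the min-max principle, each ordered eigenvalue of $H_\pm(s)$ is monotone with speed at least $1$. So it stays in $[\lambda-\delta,\lambda+\delta]$ for a set of $s$ of measure at most $2\delta$.
\end{proof}

We now prove the main result of this section.

\begin{proposition}\label{P}
Let $H$ be a finite direct sum of model operators of order $m$. List the points \eqref{model} of all summands as $\xi^1,\dots,\xi^J$, and assume that
\begin{equation}\label{kappa}
\kappa_j\ne\kappa_1\qquad\text{for all }j\ge2 .
\end{equation}
Then for every sufficiently large $\lambda=\rho^m$ there are $n$ and $k^\pm$ such that
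\begin{equation}\label{cross}
\pm(\lambda_n(k^\pm)-\lambda)\ge c\rho^{-3},\qquad \dist(\lambda,\sigma(H(k^+)))\ge c\rho^{-3}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{L1} to each summand with $M=2m+10$. Put $\delta=\rho^{-3}$.

\emph{Step 1. The curve.} By the implicit function theorem, the equation $K_1(\chi,s)=0$ has a bounded solution $\chi(s)$, $0\le s\le1$, with
\[
\chi'=O(\rho^{-1}),\qquad \chi''=-\kappa_1\rho^{-1}+O(\rho^{-2}).
\]
Put $k(s)=\rho\xi^1+(\chi(s),s)$. This curve has the form \eqref{curve}, and $E(k(s))=\lambda$ along it. We write $\psi_*=\psi_{k(s)}$; this function belongs to the summand that contains $\xi^1$.

\emph{Step 2. Choice of $s$.} Consider all pairs $(j,\theta)\ne(1,0)$ with $\theta\in\Gamma^*$ and $|k(0)+\theta-\rho\xi^j|\le2R+2$. There are $O(R^2)$ of them. For such a pair put
\[
F(s)=K_j(k(s)+\theta-\rho\xi^j),\qquad\text{so that}\quad E(k(s)+\theta)=\lambda+\rho^{m-1}F(s).
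\]
If $j=1$, then $|\theta|\le CR$ and $F=v_1\theta_1+O(R^2/\rho)$. Since $R^{2+\tau}=o(\rho)$, condition \eqref{dio} gives $|F|\ge cR^{-\tau}$ for all $s$. If $j\ge2$, then
\[
F''=v_j(\kappa_j-\kappa_1)\rho^{-1}+O(R\rho^{-2}).
\]
By \eqref{kappa}, $|F''|\ge c/\rho$. So the set where $|F|\le\rho^{-4}$ has measure $O(\rho^{-3/2})$.

Combine this with Lemma \ref{L3} ii) for each summand. Outside a set of measure $O(R^2\rho^{-3/2}+R\rho^{-1})=o(1)$ we have
\begin{equation}\label{good}
|E(k(s)+\theta)-\lambda|\ge\delta,\qquad \dist(\lambda,\sigma(H_\pm(s)))\ge\delta
\end{equation}
for all the above pairs and all summands. Fix such an $s$ and write $k=k(s)$.

\emph{Step 3. The operator $H(k)$ has exactly one eigenvalue in $[\lambda-\delta/2,\lambda+\delta/2]$.} By Lemma \ref{L1} i), there is an eigenvalue within $2\rho^{-M}$ of $\lambda$. Let $\phi$ be any normalized eigenfunction of one of the summands, with eigenvalue $E$ in this interval. Put
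\[
\phi'=\phi-(\phi,\psi_*)\psi_* .
\]
If $\phi$ and $\psi_*$ lie in different summands, then $\phi'=\phi$. Lemma \ref{L1} i) gives $|E(\xi)-E|\,|(\phi,\psi_\xi)|\le\rho^{-M}$ for all approximate solutions with quasimomentum $k$. Taking $\psi_\xi=\psi_*$, we get
\begin{equation}\label{res}
\|(H(k)-E)\phi'\|\le C\rho^{-M}.
\end{equation}
Using also \eqref{good} and Lemma \ref{L1} ii), we get $|(\phi',\psi_\xi)|\le C\rho^{3-M}$ for $\psi_*$ and for all the functions from Step 2.

By Lemma \ref{L1} iii), $|\phi'_\xi|\le C\rho^{3-M}$ for $|\xi-\rho\xi^j|\le R$. By Lemma \ref{L2}, the same bound holds for $\dist(\xi,\cR)\le2R_0$. Here the points $\xi^j$ and the set $\cR$ are those of the summand containing $\phi$.

Write $\phi'=\Pi_+\phi'+\Pi_-\phi'+\phi^0$. Every frequency of $\phi^0$ satisfies either $\dist(\xi,\cR)\le2R_0$ or $|\xi|\ge\rho R^{1/2}-2$. The frequencies of the second kind contribute $O(\rho^{-\infty})$ to $\|\phi^0\|_m$, by \eqref{reg}. Hence
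\[
\|\phi^0\|_m\le C\rho^{3-M}(\rho R^{1/2})^{m+1}\le C\rho^{2m+5-M}.
\]
A segment joining a point with $\mu>0$ to a point with $\mu<0$ meets $\cR$. So $\Theta_+$ and $\Theta_-$ are at distance at least $R_0$, and \eqref{decay} gives $\|\Pi_\pm H(k)\Pi_\mp\|=O(\rho^{-\infty})$. Applying $\Pi_\pm$ to \eqref{res}, we obtain
\[
\|(H_\pm(s)-E)\Pi_\pm\phi'\|\le C\rho^{2m+5-M}.
\]
By \eqref{good}, $\dist(E,\sigma(H_\pm(s)))\ge\delta/2$. Therefore
\[
\|\phi'\|\le C\rho^{2m+8-M}=C\rho^{-2}.
\]
Thus $\phi$ is close to a multiple of $\psi_*$. Two orthonormal functions cannot both have this property. So the interval contains only one eigenvalue, which we denote by $\lambda_n(k)$, and it is simple.

\emph{Step 4. Crossing.} Put $k^\pm=k\pm(t,0)$, where $t=c_1\delta\rho^{1-m}\operatorname{sign}v_1$ and $c_1>0$ is a small constant. By \eqref{lip} and Step 3, all eigenvalues of $H(k^\pm)$ other than $\lambda_n(k^\pm)$ stay at distance at least $\delta/4$ from $\lambda$. On the other hand,
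\[
E(k^\pm)=\lambda\pm c_1\delta\,(|v_1|+o(1)),
\]
and $H(k^\pm)$ has an eigenvalue within $2\rho^{-M}$ of this number. For small $c_1$ that eigenvalue must be $\lambda_n(k^\pm)$. This proves \eqref{cross}.
\end{proof}

{\bf Remark.} The proof uses only finitely many derivatives of the symbols. The constant $c$ in \eqref{cross} and the lower bound on $\lambda$ are uniform for a bounded family of classical symbols, provided that the ellipticity constant, the constants in \eqref{dio}, \eqref{mu}, and the numbers $|\kappa_j-\kappa_1|$ are bounded away from zero.

\section{Proof of the main results}

Call a unitary operator \emph{admissible} if it commutes with the translations by $\Gamma$, and both it and its inverse are bounded in every Sobolev space $W^s=W^{s,2}(\R^2)$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{L4}
Let $H$ be an operator \eqref{H} and let $U$ be admissible. Suppose that $U^*HU=\tilde H+S$, where $\tilde H$ satisfies the assumptions of Proposition \ref{P} and $S:W^{-2}\to W^2$ is bounded. Then $H$ has the Bethe--Sommerfeld property.
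\end{lemma}

\begin{lemma}\label{L5}
Let $P^0$ satisfy \eqref{simple}, and let the leading coefficients of $H$ be uniformly close to those of $P^0$. Then there is an admissible $U$ such that
\[
U^*HU=h_1^w\oplus\dots\oplus h_N^w+S,
\]
where $S:W^{-2}\to W^2$ is bounded and the $h_a\in S^m$ are real classical symbols. Their principal parts are the eigenvalues $P_a$ of $P$.
\end{lemma}

We also need two classical theorems. The first is the KAM theorem for smooth Hamiltonians, see \cite{Sa}, \cite{Po}.

\smallskip
{\it Let $F^0$ be smooth near $\T\times\{\xi^0\}$. Suppose that $F^0(x,\xi^0)$ is constant, that $\partial_\xi F^0(x,\xi^0)=\omega$ is a constant Diophantine vector, and that $\av{\partial_\xi^2F^0(\cdot,\xi^0)}$ is invertible. For every $s\ge1$ there is $r$ with the following property. Every smooth $F$ sufficiently close to $F^0$ in $C^r$ has a smooth invariant Lagrangian torus $y\mapsto(\Phi(y),\Xi(y))$, on which the flow is $\dot y=\omega$. Here $\Phi-\mathrm{id}$ and $\Xi-\xi^0$ are periodic, and they tend to zero in $C^s$ as $F\to F^0$ in $C^r$.}
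\smallskip

The second is Egorov's theorem, see \cite[Ch.~VIII]{Ta}.

\smallskip
{\it Let $g_t\in S^1$, $0\le t\le1$, be a smooth family of real classical symbols. Let $\Psi$ be the time one map of the Hamiltonian flow of their principal parts, and let $i\dot U_t=g_t^wU_t$, $U_0=1$. Then $U_1$ is admissible. If $h\in S^m$ is real and classical with principal part $P$, then $U_1^*h^wU_1=\tilde h^w+S$. Here $\tilde h\in S^m$ is real and classical with principal part $P\circ\Psi$, and $S:W^{-L}\to W^L$ is bounded for every $L$.}
\smallskip

We shall use the following observation twice. Let $P$ be a scalar symbol, homogeneous of degree $m$. Suppose that $P$ is constant on a Lagrangian graph $\xi=\nabla u(x)$ with periodic $\nabla u$, and that $\partial_\xi P(x,\nabla u)=\omega$ is a constant Diophantine vector. By Euler's identity, $\omega\cdot\nabla u=mP$ is constant. Comparing Fourier coefficients, we find that
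\begin{equation}\label{const}
\nabla u\ \text{is constant}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T2}]
i) The diffeomorphism in the definition of a Diophantine torus induces an admissible change of variables, which preserves the form \eqref{H} and the convexity of $P$. After it and a rotation, we may assume that $\partial_\xi P(x,\nabla u)=(v_1,0)$ is constant and that \eqref{dio} holds. By \eqref{const}, $\nabla u=\xi^1$ is constant. Put $\xi^2=-\xi^1$.

Since $P$ is even, $P=1$ and $\partial_{\xi_2}P=0$ at both $\xi^1$ and $\xi^2$. The strictly convex curve $P(x,\cdot)=1$ has exactly two points whose normal is parallel to $(1,0)$. Also $\partial_{\xi_2}^2P>0$. Hence \eqref{model} holds, and $H$ is a model operator. Finally, $v_2=-v_1$, so that $\kappa_2=-\kappa_1\ne0$. Lemma \ref{L4} with $S=0$ completes the proof.

ii) In the same coordinates, $F^0=P$ satisfies the assumptions of the KAM theorem at $\xi^0=\xi^1$. So every sufficiently close symbol has an invariant Lagrangian graph with the same frequency. By homogeneity we can move this graph to the energy level $1$. Positivity of the Hessian is preserved, so i) applies.
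\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Rotate the plane as in Lemma \ref{L0} ii), and apply Lemma \ref{L5}. The eigenvalues $P_a$ are close to $P_a^0$ in $C^r$ on compact sets away from $\xi=0$. Fix $a$ and consider the points $\xi^j\in S_a$ from Lemma \ref{L0}.

At such a point $\partial_\xi P_a^0=(v_j,0)$ with $v_j\ne0$, and this vector is Diophantine. Euler's identity $(\partial_\xi^2P^0_a)\xi=(m-1)\partial_\xi P_a^0$ gives
\[
\xi_1^j\det\partial_\xi^2P_a^0(\xi^j)=(m-1)v_j^2\kappa_j^0\ne0 .
\]
So the KAM theorem, with $s=4$, applies to $P_a$ near $\xi^j$. It yields a diffeomorphism $\Phi_j$ close to the identity in $C^4$. Consider the transformed symbol
\[
P_{a,j}(y,\eta)=P_a\bigl(\Phi_j(y),\Phi_j'(y)^{-\top}\eta\bigr).
\]
It has an invariant Lagrangian graph on which $\partial_\eta P_{a,j}=(v_j,0)$. The energy is constant on this graph, since the orbits are dense in it. By \eqref{const}, the graph is $\eta=\mathrm{const}$. After rescaling, we obtain a point $\eta^j$ close to $\xi^j$ with
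\begin{equation}\label{flat}
P_{a,j}(y,\eta^j)=1,\qquad \partial_{\eta_2}P_{a,j}(y,\eta^j)=0\qquad\text{for all }y .
\end{equation}

We now perform all these changes of variables at once. Let $X_{j,t}$ be the periodic vector field that generates the isotopy $\mathrm{id}+t(\Phi_j-\mathrm{id})$. Choose smooth functions $\chi_j(\xi)$, homogeneous of degree zero and with disjoint supports, such that $\chi_j=1$ in a cone around $\xi^j$. Put
\[
g_t(x,\xi)=\sum_{\xi^j\in S_a}\chi_j(\xi)\,X_{j,t}(x)\cdot\xi,
\]
cut off near $\xi=0$. The homogeneous time one map $\Psi$ is $C^2$-close to the identity for $|\xi|=1$. In a fixed smaller cone around $\xi^j$ it is the cotangent lift of $\Phi_j$.

By Egorov's theorem, an admissible conjugation turns $h_a^w$, up to a smoothing operator, into an operator with principal symbol $\tilde P_a=P_a\circ\Psi$. This symbol is $C^2$-close to $P_a^0$ for $|\xi|=1$, and it equals $P_{a,j}$ in the smaller cone around $\xi^j$.

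On the unit circle, $\partial_{\xi_2}P_a^0$ vanishes only in the directions of the points $\xi^j$, and these zeros are simple. Hence, for each $x$, the function $\partial_{\xi_2}\tilde P_a(x,\cdot)$ has one simple zero near each of these directions and no other zeros. By \eqref{flat}, this zero is the direction of $\eta^j$. So we have obtained a model operator with the points $\eta^j$.

The numbers \eqref{vk} of the $N$ model operators are close to the $\kappa_j^0$. By Lemma \ref{L0} ii), they satisfy \eqref{kappa}. All the smallness conditions involve only the principal symbol. Lemma \ref{L4} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Suppose that the statement fails. Then there is a sequence of operators $H^{(i)}$, each with a gap, whose coefficients converge to those of $H^0$ in $C^\infty$. Apply the preceding proof to them, using the KAM theorem with $s=s(i)$ tending to infinity slowly. Then the diffeomorphisms $\Phi_j$ tend to the identity in $C^\infty$. The resulting model symbols and the remainders $S$ form bounded families, and $\kappa_j\to\kappa_j^0$. By the remark after Proposition \ref{P}, there is one $\lambda_0$ such that $\sigma(H^{(i)})\supset[\lambda_0,\infty)$ for all large $i$.

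By the min-max principle, each band function of $H^{(i)}$ converges uniformly to the corresponding band function of $H^0$. The first band of $H^0$ is $[0,\lambda_*]$ with $\lambda_*>0$. So for large $i$ the first band of $H^{(i)}$ contains $[\inf\sigma(H^{(i)}),\lambda_*/2]$. By Lemma \ref{L0} iii), the interval $[\lambda_*/2,\lambda_0]$ is covered by the interiors of finitely many bands of $H^0$. Hence it lies in $\sigma(H^{(i)})$ for large $i$. Thus $H^{(i)}$ has no gap, a contradiction.
\end{proof}

We finish with the two examples announced in the Introduction.

\smallskip
{\bf Example 1.} Identify $\R^2$ with $\C$ and let $\Gamma=\Z+i\Z$. Let $w$ be smooth, periodic, positive off $\Gamma$, and equal to $|z|^2$ near $0$. Off $\Gamma$ put
\[
H=w^{-1}\Delta\,w^2\Delta\,w^{-1}.
\]
Near $0$, both $H$ and $\Delta^2$ map $|z|^se^{il\arg z}$ to
\[
(s^2-l^2)\bigl((s-2)^2-l^2\bigr)|z|^{s-4}e^{il\arg z}.
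\]
So they coincide there, and $H$ extends to an operator \eqref{H} with real coefficients and principal part $\Delta^2$.

Let $\sigma_W$ be the Weierstrass sigma function of $\Gamma$. It has simple zeros on $\Gamma$, and $|\sigma_W(z)|e^{-\pi|z|^2/2}$ is periodic. Then $\phi=w/\sigma_W$ is smooth and has Gaussian decay. Since $1/\sigma_W$ is harmonic off $\Gamma$, we have $H\phi=0$. Thus $H$ has an eigenvalue. The idea of cancelling the poles of such a function by periodic zeros is taken from the theory of flat bands in twisted bilayer graphene \cite{TKV}.

\smallskip
{\bf Example 2.} Let $\mathcal E$ be a Hermitian line bundle of degree one over $\T$, with a connection of constant curvature. The bundle $\mathcal E\oplus\mathcal E^*$ is trivial. In a global unitary frame its connection Laplacian is $(D-A(x))^2$, where $A_1,A_2$ are smooth periodic Hermitian $2\times2$ matrices. This is an operator \eqref{H} with principal symbol $|\xi|^2I_2$. On $\R^2$ it is unitarily equivalent to the direct sum of two Landau Hamiltonians with opposite fields. Its spectrum is the set of Landau levels, so it has infinitely many gaps.

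\section{Appendix}

\begin{proof}[Proof of Lemma \ref{L4}]
The operator $S$ is symmetric and commutes with the translations by $\Gamma$. For almost every $k$, the operator $H(k)$ is unitarily equivalent to $\tilde H(k)+S(k)$, and
\[
|(S(k)\phi,\phi)|\le C\|\phi\|_{-2}^2 .
\]
Let $\phi$ be a normalized eigenfunction of $\tilde H(k)+tS(k)$, $0\le t\le1$, with eigenvalue $E$. The eigenvalue equation gives $|E|\,\|\phi\|_{-m}\le C$. By interpolation, $\|\phi\|^2_{-2}\le C(1+|E|)^{-4/m}$.

By the Hellmann--Feynman formula, the same quantity bounds the $t$-derivative of the eigenvalue. Hence the band functions of $H$ and $\tilde H$ satisfy
\[
|\lambda_n(k)-\tilde\lambda_n(k)|\le C(1+|\tilde\lambda_n(k)|)^{-4/m}.
\]
By continuity this holds for all $k$. Near $\lambda=\rho^m$ the right-hand side is $O(\rho^{-4})$. So \eqref{cross} for $\tilde H$ implies \eqref{cross} for $H$, with a smaller constant $c$. Since $\lambda^{-2}\le\rho^{-4}$, properties (a) and (b) follow.
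\end{proof}

\begin{proof}[Proof of Lemma \ref{L5}]
The complex eigenline bundles of $P^0$ over the unit circle are trivial. So there is a smooth unitary matrix $u^0(\xi)$, homogeneous of degree zero, that diagonalizes $P^0$. Multiplying one column by a power of $(\xi_1+i\xi_2)/|\xi|$, we make the winding number of $\det u^0$ zero. Then the loop $u^0$ is contractible in $U(N)$.

Project the columns of $u^0$ onto the eigenlines of $P(x,\xi)$ and normalize them. This gives a unitary symbol $u(x,\xi)$, close to $u^0$, that diagonalizes $P$. It is joined to the identity by a smooth family $u_t$ of unitary periodic symbols of degree zero.

Let $g_t=i\dot u_tu_t^*$, cut off near $\xi=0$. This symbol is Hermitian. The solution of $i\dot U_t=g_t^wU_t$, $U_0=1$, is admissible. By the usual transport equations, it is a classical pseudodifferential operator with principal symbol $u_t$, up to a smoothing operator. So $U_1^*HU_1$ has the principal symbol $\operatorname{diag}(P_1,\dots,P_N)$.

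Suppose that the off-diagonal part has order $m-l$, where $l\ge1$, and leading symbol $(z_{ab})$. Put
\[
g_{ab}=\frac{iz_{ab}}{P_a-P_b}\quad(a\ne b),\qquad g_{aa}=0,
\]
and cut this symbol off near $\xi=0$. It is Hermitian and has order $-l$. Conjugation by the admissible operator $e^{ig^w}$ adds $i(P_a-P_b)g_{ab}=-z_{ab}$ to the leading off-diagonal symbol. So it lowers the order of the off-diagonal part by one. After $m+3$ steps this order is at most $-4$, and we include the off-diagonal part in $S$.
\end{proof}

\end{document}
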